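\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hgt}{\operatorname{ht}}

\title{2-Fano manifolds with a torus action of complexity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the complex projective manifolds that carry a torus action of complexity one and have positive second Chern character. They are the projective spaces and the quadrics of dimensions three and four. In particular, a 2-Fano manifold with such an action has Picard number one. The proof adapts the study of the minimum of the Duistermaat--Heckman function by Charton, Sabatini and Sepe to the fibration swept out by minimal rational curves.
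\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Fano manifold $X$ is {\bf 2-Fano} if its second Chern character $\ch_2(X)=\frac12c_1^2-c_2$ is {\bf positive}, i.e., has positive degree on every surface in $X$. De Jong and Starr introduced this condition in their work on rational surfaces in Fano manifolds \cite{dJS1,dJS2}. It is very restrictive. The 2-Fano manifolds of index at least $\dim X-2$ are classified in \cite{AC13}, and the homogeneous ones in \cite{A22}. All known examples have Picard number one, which raises the following question (see \cite[Introduction]{A23}).

\begin{problem}\label{prob}
Does every 2-Fano manifold have Picard number one?
\end{problem}

Manifolds with large symmetry are the natural place to look for a counterexample. The {\bf complexity} of an effective action of an algebraic torus $T$ on $X$ is $\dim X-\dim T$. In complexity zero, no counterexample exists in dimension at most eight \cite{SSS}, in the presence of an extremal contraction of fiber type \cite{Sato}, or for certain degrees of the minimal rational curves \cite{A23}. Complexity one is a much larger class. Its rational members of Picard number one are the projective spaces and the quadrics $Q^3$ and $Q^4$ \cite{LS}, and the non-toric ones of Picard number two are listed in \cite{FHN}. We know of no result on Problem \ref{prob} that covers this class in arbitrary Picard number.

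\subsection{The results}
We solve Problem \ref{prob} in complexity one, in every dimension. The Fano condition is not needed.

\begin{theorem}\label{thm:main}
Let $X$ be a complex projective manifold of dimension $n\ge2$ with an effective action of an $(n-1)$-dimensional torus. Then $\ch_2(X)$ is positive if and only if $X$ is isomorphic to $\PP^n$, $Q^3$ or $Q^4$.
\end{theorem}

\begin{corollary}
If $X$ is a 2-Fano $n$-fold other than $\PP^n$, $Q^3$ and $Q^4$, then every torus in $\operatorname{Aut}(X)$ has dimension at most $n-2$. This applies to any 2-Fano manifold of Picard number at least two.
\end{corollary}

Toric manifolds are included, by restriction to a subtorus. They form the easiest case, and most of the paper concerns the non-toric ones. We do not solve Problem \ref{prob} in higher complexity, but the following obstruction holds there as well. We say that a projective $T$-manifold is {\bf GKM} if its fixed points are isolated and the weights at each of them are pairwise linearly independent.

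\begin{theorem}\label{thm:fib}
Let a torus $T$ act on a projective manifold $X$. Suppose that an invariant open subset of $X$ has a smooth proper $T$-invariant map onto a base of positive dimension, with fibers equivariantly isomorphic to a GKM manifold $F$ of positive dimension. If the restriction of $T_F$ to each invariant curve is a sum of copies of $\cO$, $\cO(1)$ and $\cO(2)$, then $\ch_2(X)$ is not positive.
\end{theorem}

The hypotheses on $F$ hold for projective spaces and quadrics with the action of a maximal torus. Nothing is assumed about the degenerate fibers.

The key idea comes from Charton, Sabatini and Sepe \cite[Sections 2.2 and 4.1]{CSS}, who build on \cite{SS}. The Duistermaat--Heckman function of a tall complexity one space is concave, so it is minimal at a vertex. The normal line bundles of the fixed surface over that vertex then have non-positive degree. In \cite{CSS} this is played against the positivity of $c_1$. We apply it to the family of fibers over a curve, and play it against the positivity of $\ch_2$.

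We borrow two further ideas. Testing $\ch_2$ on the ruled surface spanned by the two largest summands is standard for projective bundles \cite{dJS1,Sato}. Using minimal rational curves to find a fibration is the strategy of \cite{A23}, which follows \cite{AC12,CFH}. There the fibration is improved by birational modifications, whereas we work directly with its degenerate fibers.

\subsection{Structure of the paper}
Section \ref{sec:ruled} bounds $\ch_2$ on ruled surfaces. In Section \ref{sec:low} we study lowest sections and prove Theorem \ref{thm:fib}. In Section \ref{sec:cox} we show that a rational manifold of complexity one with positive $\ch_2$ is generically fibered in projective spaces or quadrics. The fibers need not be GKM. We deal with this in Section \ref{sec:proof}, where we prove Theorem \ref{thm:main}.

\subsection{Conventions}
We work over $\C$. Throughout, $X$ is a projective manifold of dimension $n\geq2$, and degrees of curves are taken with respect to a fixed very ample line bundle $L$. If $\ch_2(X)$ is positive and $g:S\to X$ is a morphism from a smooth projective surface, then $\ch_2(g^*T_X)\ge0$, and the inequality is strict when $g(S)$ is a surface.

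\section{The second Chern character on ruled surfaces}\label{sec:ruled}

A {\bf ruled surface} is a smooth projective surface $S$ with a morphism to a smooth curve $C$ whose general fiber is $\PP^1$. Let $f$ be the class of a fiber. An {\bf axis} is a rational divisor class $\xi$ with $\xi\cdot f=1$ and $\xi^2=0$. Each section $\Gamma$ gives an axis $\xi_\Gamma=\Gamma-\frac12(\Gamma^2)f$.

A vector bundle $E$ on $S$ has {\bf type} $(\delta_j)$ if it restricts to $\bigoplus\cO(\delta_j)$ on a general fiber. We write $E^\delta\subset E$ for the saturated subsheaf that restricts there to the sum of the summands of degree at least $\delta$.

\begin{lemma}\label{lem:ruled}
Let $\xi$ be an axis, and let $E$ have type $(\delta_j)$ with all $\delta_j\ge0$.
\begin{enumerate}
\item Every divisor class $D$ satisfies $D^2\le2(D\cdot f)(D\cdot\xi)$.
\item We have $\ch_2(E)\le\sum_{\delta\ge1}c_1(E^\delta)\cdot\xi$.
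\item If $\Gamma$ is a section and $E^\delta_\Gamma$ is the saturation of $E^\delta|_\Gamma$ in $E|_\Gamma$, then
$$\ch_2(E)\le\sum_{\delta\ge1}\deg E^\delta_\Gamma-\frac{\Gamma^2}{2}\sum_j\delta_j^2 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
The class $D-(D\cdot f)\xi$ is orthogonal to $f$, so its square is non-positive by the Hodge index theorem. This is (1).

Split $E$ over the generic fiber, order the summands by decreasing degree, and saturate the partial sums. The quotients of this filtration are torsion-free of rank one, and their first Chern classes $D_j$ satisfy $D_j\cdot f=\delta_j$. Hence $\ch_2(E)\le\frac12\sum D_j^2\le\sum\delta_jD_j\cdot\xi$, which is (2).

The sheaf $E^\delta$ is reflexive, hence locally free, and $E^\delta|_\Gamma\to E|_\Gamma$ is injective. Thus $c_1(E^\delta)\cdot\Gamma\le\deg E^\delta_\Gamma$. Since $\sum_{\delta\geq1} c_1(E^\delta)\cdot f=\sum\delta_j^2$, part (3) follows from (2) with $\xi=\xi_\Gamma$.
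\end{proof}

The next statement is essentially known (cf.\ \cite{dJS2,AC12}).

\begin{lemma}\label{lem:two}
Let $S$ be a ruled surface and let $g:S\to X$ immerse the general fiber. If $E$ is a direct summand of $g^*T_X$ of type $(2,0,\dots,0)$ that contains the tangent directions of the fibers, then $\ch_2(E)\le0$.
\end{lemma}

\begin{proof}
After a base change we may assume that all fibers are reduced trees of rational curves. In each fiber choose a component that is not contracted by $g$, and blow down the others. We obtain $\beta:S\to S'$, where $S'$ is a $\PP^1$-bundle, and an axis $\xi=-\frac12\beta^*K_{S'/C}$. The map $dg:T_{S'/C}\dashrightarrow E^2$ is an isomorphism on the general fiber and at the generic point of each chosen component. So $c_1(E^2)-2\xi$ is represented by a $\beta$-exceptional divisor, and $c_1(E^2)\cdot\xi=0$. Since $E^1=E^2$, Lemma \ref{lem:ruled}(2) gives the result.
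\end{proof}

\section{Invariant fibrations and their lowest sections}\label{sec:low}

\subsection{Heights and normal degrees}
Let a diagonalizable group $G$, possibly disconnected, act on $X$.

\begin{definition}
An {\bf invariant fibration with fiber $F$} is a smooth proper $G$-invariant map $X_0\to Z_0$, where $X_0\subset X$ is open and invariant, $\dim Z_0\ge1$, and all fibers are equivariantly isomorphic to $F$.
\end{definition}

Given such a fibration, we fix a smooth projective curve $C$, an open subset $C_0$, a non-constant map $C_0\to Z_0$, and an equivariant identification of the pullback of $X_0$ with $C_0\times F$. These data are obtained from a curve in the scheme of equivariant isomorphisms between $F$ and the fibers.

A map $C_0\to F$ extends to a map $\Gamma:C\to X$, which we call a {\bf section}. Its {\bf height} is $\hgt(\Gamma)=\deg\Gamma^*L$. A point $q\in F$ gives a constant section $\Gamma_q$, and we put $\hgt(q)=\hgt(\Gamma_q)$. At fixed points, these heights play the role of the values of the Duistermaat--Heckman function at the vertices.

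If $\Gamma$ is fixed by $G$, then $\Gamma^*T_X$ is a sum of weight bundles $N_\alpha$. The normal bundle of a fiber is trivial with trivial action, so the non-zero weights are those of the tangent space of $F$. A weight $\alpha$ is {\bf non-resonant} if it has infinite order and no multiple $k\alpha$ with $k\ge2$ is a weight.

\begin{lemma}\label{lem:edge}
Let $\Gamma$ be a fixed section, let $\alpha$ be a non-resonant weight, and let $N\subset N_\alpha$ be a line subbundle. There exist a ruled surface $S\to C$ and a map $S\to X$ with the following properties. The general fiber maps onto the closure $\ell$ of a one-dimensional orbit that leaves $\Gamma$ in the direction $N$, and $\Gamma$ lifts to a section of $S$ with $\Gamma^2=\deg N$. Moreover, the section $\Gamma'$ traced by the other end of $\ell$ satisfies
\begin{equation}\label{eq:conc}
\hgt(\Gamma')\le\hgt(\Gamma)-\deg \ell\cdot\deg N .
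\end{equation}
\end{lemma}

\begin{proof}
The group $G/\ker\alpha\cong\C^*$ acts on the manifold $X^{\ker\alpha}$, and its only positive weight along $\Gamma$ is $1$. By \cite{BB}, the cell attracted to the fixed component containing $\Gamma$ is an affine space bundle with equivariant transition maps. All its weights equal $1$, so these maps are linear and the cell is a vector bundle. This gives an equivariant map from the total space of $N$ to $X$.

Compactify $N$ to a $\PP^1$-bundle and resolve the map by blowing up over the section at infinity. The pullback of that section has class $\Gamma-(\deg N)f$ and is the sum of $\Gamma'$ and an effective divisor. Since $L$ is nef, \eqref{eq:conc} follows.
\end{proof}

Inequality \eqref{eq:conc} expresses concavity along an edge. It shows that $\deg N\le0$ whenever $\hgt(\Gamma)\le\hgt(\Gamma')$, as in \cite{CSS}.

\begin{proposition}\label{prop:crit}
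Let $q\in F$ be an isolated fixed point. Suppose that the non-zero weight bundles of $\Gamma_q^*T_X$ split into line bundles $N_1,\dots,N_k$ of degrees $n_1\ge\dots\ge n_k$, with $n_j\le0$ for $j\ge2$. Suppose that the weight of $N_1$ is non-resonant, and let $\ell$ be the corresponding orbit closure. Assume one of the following:
\begin{enumerate}
\item $F=\PP^k$ and $\ell$ is a line;
\item the weights of the $N_j$ are distinct, $\ell$ is smooth, and $T_F|_\ell$ is a sum of copies of $\cO$, $\cO(1)$ and $\cO(2)$.
\end{enumerate}
Then $\ch_2(X)$ is not positive.
\end{proposition}

\begin{proof}
Let $g:S\to X$ be the surface of Lemma \ref{lem:edge} for $N_1$, and put $E=g^*T_X$. The image of $g$ is a surface because $C_0\to Z_0$ is not constant. The type of $E$ is that of $T_F|_\ell$, completed by zeros.

For $\delta\ge1$, the bundle $E^\delta_\Gamma$ is a sum of some of the $N_j$. In case (1) this holds because $E^1_\Gamma=\bigoplus N_j$ and $E^2_\Gamma=N_1$. In case (2) it holds because $E^\delta_\Gamma$ is invariant. So we can label the type of $T_F|_\ell$ as $(\delta_1,\dots,\delta_k)$, with $\delta_1=2$, in such a way that Lemma \ref{lem:ruled}(3) reads
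$$\ch_2(E)\le\sum_j\delta_j\Bigl(n_j-\frac{\delta_jn_1}{2}\Bigr).$$
A term with $\delta_j=2$ is non-positive since $n_j\le n_1$. A term with $\delta_j=1$ is non-positive since $n_j\le\min(0,n_1)\le n_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fib}]
Choose a fixed point $q\in F$ of minimal height. Its weights are distinct and non-resonant. Each is tangent to a smooth invariant curve that ends at another fixed point. By \eqref{eq:conc}, all $n_j$ are non-positive, and Proposition \ref{prop:crit} applies.
\end{proof}

\subsection{Fibers with a line of fixed points}
When the fixed points are not isolated, a section that moves can take the place of the lowest one.

\begin{proposition}\label{prop:line}
Suppose that $C=\PP^1$, that $F=\PP^m$ with $m\ge2$, and that $G=(\C^*)^{m-1}$ scales the last $m-1$ coordinates. Then $\ch_2(X)$ is not positive.
\end{proposition}

\begin{proof}
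The fixed locus in $F$ consists of a line $\Lambda$ and coordinate points $q_1,\dots,q_{m-1}$. All non-zero weights are non-resonant. Let $q$ be the lowest of the $q_l$. By \eqref{eq:conc}, the weight bundles pointing from $q$ to the other $q_l$ have non-positive degree. The one pointing to $\Lambda$ is $\cO(c_1)\oplus\cO(c_2)$ with $c_1\ge c_2$. If $c_2\le0$, Proposition \ref{prop:crit} applies.

Suppose that $c_2>0$, and let $g:S\to X$ resolve $C\times\Lambda\dashrightarrow X$. There are uncountably many subbundles $\cO(c_2)\subset\cO(c_1)\oplus\cO(c_2)$. By Lemma \ref{lem:edge}, they give distinct sections of $S$ of height less than $\hgt(q)$. A surface has only countably many negative curves, so one of these sections $\Gamma$ has $\Gamma^2\ge0$.

Decompose $g^*T_X=E_0\oplus\bigoplus N_l$ by weights, where $N_l$ points to $q_l$ and $N_l\cdot f=1$. Since $\hgt(\Gamma)<\hgt(q_l)$, inequality \eqref{eq:conc} gives $N_l\cdot\Gamma\le0$. Thus $N_l^2\le2N_l\cdot\xi_\Gamma\le0$. Finally, $\ch_2(E_0)\le0$ by Lemma \ref{lem:two}.
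\end{proof}

\section{Minimal rational curves in complexity one}\label{sec:cox}

In this section $X$ is rational, carries an action of complexity one, and has positive $\ch_2$.

\subsection{Cox coordinates}
We use the following description of the Cox ring of $X$ (see \cite{HS} and \cite[Sections 3.4 and 4.4]{ADHL}). It is generated by variables $x_\rho$, $\rho\in R$, that define divisors $D_\rho$. There are disjoint {\bf blocks} $R_0,\dots,R_r\subset R$ and monomials $P_i=\prod_{\rho\in R_i}x_\rho^{l_\rho}$, with $l_\rho\geq1$, all of the same class $P$. The ring is the complete intersection defined by relations
\begin{equation}\label{eq:rel}
P_i=\alpha_iP_0+\beta_iP_1,\qquad 2\le i\le r,
\end{equation}
and any two of the $P_i$ are linearly independent. Variables that lie in no block are {\bf free}. If there are no relations, we put $r=1$ and $P=0$ and regard all variables as free.

Let $\bar X\subset\C^R$ be defined by \eqref{eq:rel}. Then $X=\hat X/H$, where $\hat X\subset\bar X$ is smooth and open, and $H$ is a torus that acts diagonally on $\C^R$ and freely on $\hat X$. The cocharacters of $H$ form the lattice $N_1(X)\subset\mathbb Z^R$ of curve classes, with $b_\rho=D_\rho\cdot b$. The points of $\hat X$ are called {\bf stable}. Stability of a point of $\bar X$ depends only on which coordinates vanish. We let $\TT\subset(\C^*)^R$ be the subgroup on which all the $P_i$ agree. It contains $H$ and acts on $\hat X$.

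The bundle $\widetilde T=\ker\bigl(\bigoplus\cO(D_\rho)\to\cO(P)^{r-1}\bigr)$ of solutions of the linearized relations is an extension of $T_X$ by a trivial bundle. Hence
\begin{equation}\label{eq:ch}
c_1(X)=\sum D_\rho-(r-1)P,\qquad 2\ch_2(X)=\sum D_\rho^2-(r-1)P^2 .
\end{equation}
A block $R_i$ is {\bf singular} at a point if $P_i$ and $dP_i$ vanish there. By the Jacobian criterion,
\begin{equation}\label{eq:jac}
\text{at a stable point, at most two blocks are singular.}
\end{equation}

\begin{lemma}\label{lem:toric}
Let $x_0$ be a variable of $R_0$ with exponent at least $2$. Let $Y$ be a connected component of the common zero locus in $X$ of $x_0$ and some free variables. Assume that $Y$ has a point where no other variable vanishes. Then these equations are transversal, and $Y$ is a smooth toric variety whose boundary is the locus where another variable vanishes. At each point of $Y$, at most one of $R_1,\dots,R_r$ is singular, and the vanishing variables of that block are local equations of boundary divisors.
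\end{lemma}

\begin{proof}
The block $R_0$ is singular along $Y$. Where $P_1\ne0$, the relations can be solved for non-vanishing variables. Where $P_1=0$, all the $P_i$ vanish. By \eqref{eq:jac} there is then $j\ge1$ such that each block other than $R_0$ and $R_j$ has exactly one vanishing variable, of exponent one. The relations eliminate these $r-1$ variables, which on $Y$ are unit multiples of $P_j$. The remaining variables are local coordinates on $\hat X$. Finally, $\TT$ is transitive on the locus where only the given variables vanish.
\end{proof}

\subsection{Curves of minimal degree}
Fix a very general point of $X$, so that every rational curve through it is free. Rescale the variables so that it lifts to $\mathbf 1=(1,\dots,1)$. Choose a non-constant map $\PP^1\to X$ that sends $\infty$ to this point and has minimal degree. Let $a$ be its class. Then $a_\rho\ge0$ for all $\rho$, and we put
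$$A=\{\rho\mid a_\rho>0\},\qquad a_P=P\cdot a,\qquad e=c_1(X)\cdot a=\sum a_\rho-(r-1)a_P .$$
The curve is free, so $e\ge2$. If $e=2$, its splitting type is $(2,0,\dots,0)$, and its deformations sweep out a surface that contradicts Lemma \ref{lem:two}. Hence $e\ge3$.

A {\bf tuple} is a family $(u_\rho(z))$ of monic polynomials of degrees $a_\rho$ that satisfies \eqref{eq:rel}. It is {\bf trivial} if $u_\rho=(z-c)^{a_\rho}$ for some $c$ and all $\rho$. The tuples whose values are all stable correspond to the maps of class $a$ that send $\infty$ to $[\mathbf 1]$.

\begin{lemma}\label{lem:tuples}
All values of a non-trivial tuple are stable. Moreover,
$$\Theta:=\sum a_\rho^2-(r-1)a_P^2>0 .$$
\end{lemma}

\begin{proof}
Consider the non-trivial tuples modulo affine changes of $z$. They form a subset $\mathcal H$ of a weighted projective space of dimension $\sum a_\rho-2$, cut out by $(r-1)a_P$ equations. Since $e-2\ge1$, the set $\mathcal H$ has positive dimension and is connected. (Pull back to an ordinary projective space and use the connectedness theorem \cite[Section 3.3]{Laz}.)

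The tuples with stable values form a non-empty open subset $\mathcal H^\circ$. By minimality of the degree, every one-pointed genus zero stable map of class $a$ that sends the marked point to $[\mathbf 1]$ has irreducible domain. These stable maps form a proper family, so $\mathcal H^\circ$ is also closed. Hence $\mathcal H^\circ=\mathcal H$.

Take a complete curve in $\mathcal H$. On a finite cover of it, the coefficients of the $u_\rho$ are sections of powers of a line bundle of positive degree. The homogenized polynomials define a morphism $g$ from a $\PP^1$-bundle to $X$, with $g^*D_\rho=a_\rho\eta$ and $\eta^2>0$. Its image is a surface, and $2\ch_2(g^*T_X)=\Theta\eta^2$ by \eqref{eq:ch}.
\end{proof}

Let $\hat F\subset\bar X$ be the set of points whose coordinates outside $A$ equal $1$ and whose coordinates in $A$ are not all zero. Put $F=\hat F/a(\C^*)$. Call a block {\bf simple} if it has exactly one variable $t_i$ in $A$ and this variable has exponent one.

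\begin{proposition}\label{prop:types}
After relabeling the blocks, one of the following holds. In each case $a_\rho=1$ for all $\rho\in A'$.
\begin{enumerate}
\item[(a)] The set $A'=A$ consists of free variables, and $F=\PP^m$ with $m\ge2$.
\item[(b)] The blocks $R_2,\dots,R_r$ are simple, and $A'=A\smallsetminus\{t_2,\dots,t_r\}$ is a set of homogeneous coordinates on $F=\PP^m$, with $m\ge2$.
\item[(c)] The blocks $R_3,\dots,R_r$ are simple, and $A'=A\smallsetminus\{t_3,\dots,t_r\}$ contains no free variable. On $\hat F$ we have $P_1=x_1x_1'$, $P_2=x_2x_2'$, and either $P_0=x_0^2$ or $P_0=x_0x_0'$. Thus $F=Q^3$ or $F=Q^4$.
\end{enumerate}
In cases (a) and (b) all points of $F$ are stable. In case (c) the unstable points are coordinate points.
\end{proposition}

\begin{proof}
{\bf Case 1: $a_P=0$, or at most two blocks are not simple.} Define $A'$ as in (a) or (b). The polynomials $u_\rho$ with $\rho\in A'$ are arbitrary and determine the tuple. Suppose that $a_\sigma\ge2$ for some $\sigma\in A'$. Take $u_\sigma=z^{a_\sigma-1}(z-1)$, and $u_\rho=z^{a_\rho}$ for the other $\rho\in A'$. At $z=0$ all variables in $A$ vanish. This point is stable by Lemma \ref{lem:tuples} and is fixed by $a(\C^*)$, which is impossible.

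So $a_\rho=1$ on $A'$, and $F=\PP^m$ with $m=e-1$. Every point of $F$ lies on a line through $[\mathbf 1]$, so it is stable by Lemma \ref{lem:tuples}.

{\bf Case 2: $a_P>0$ and $s\ge3$ blocks are not simple.} Suppose that $A$ contains a free variable. Take $u_\rho=(z-1)^{a_\rho}$ for the free variables and $u_\rho=z^{a_\rho}$ for the others. The value at $z=0$ contradicts \eqref{eq:jac}. So $A$ contains no free variable. Let $A'$ be the part of $A$ in the $s$ non-simple blocks. Then
$$e=\sum_{A'}a_\rho-(s-2)a_P,\qquad\Theta=\sum_{A'}a_\rho^2-(s-2)a_P^2 .$$

Let $I\subset A'$ meet each of these $s$ blocks. The conditions $u_\rho(0)=0$ for $\rho\in I$ kill the constant terms of the $s-2$ relations among them. So the tuples satisfying these conditions form a cone of dimension at least $e-|I|+s-2$, and only its vertex is trivial. By Lemma \ref{lem:tuples},
\begin{equation}\label{eq:count}
\text{if } |I|-s+2<e, \text{ then $\hat F$ has a stable point where $I$ vanishes.}
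\end{equation}

Call a non-simple block {\bf ramified} if one of its variables in $A$ has exponent at least $2$, and let $k$ be the number of ramified blocks. We can make three blocks singular with $|I|=s+\max(3-k,0)$. By \eqref{eq:jac}, \eqref{eq:count} and $e\ge3$, we obtain $k\le2$ and $e\le5-k$.

Let $\sigma_i=\sum_{R_i}a_\rho$, and list the ramified blocks first. An unramified non-simple block satisfies $\sigma_i=a_P\ge2$ and $\sum_{R_i}a_\rho^2\le a_P^2-2(a_P-1)$.
\begin{itemize}
\item If $k=0$, then $e=2a_P\le5$, so $a_P=2$. Now $\Theta=8-2s>0$ gives $s=3$ and $F=Q^4$.
\item If $k=1$, then $e=a_P+\sigma_0\le4$. If $a_P=2$, then $P_0=x_0^2$ on $\hat F$, and $\Theta=7-2s>0$ gives $s=3$ and $F=Q^3$. If $a_P=3$, then $P_0=x_0^3$ on $\hat F$ and $e=4$. In this case $\Theta>0$ forces $s=3$, with two variables of degrees $1$ and $2$ in each unramified block. Apply \eqref{eq:count} to the three variables of degree $1$. The resulting stable point is fixed by $a(-1)\neq1$, which is impossible.
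\item If $k=2$, then $e=\sigma_0+\sigma_1=3$, say with $\sigma_0=1$ and $\sigma_1=2$. If $R_1$ has two variables in $A$, then $a_P\ge3$ and $\Theta\le3-4$. If it has one, then $a_P\ge4$ and $\Theta\le5-6$. Both contradict $\Theta>0$.
\end{itemize}

This proves (c). By Lemma \ref{lem:tuples}, the lines of $F$ through $[\mathbf 1]$ consist of stable points. They sweep out a hyperplane section, so the unstable locus is finite. It is invariant under the diagonal torus of the quadric, so it consists of coordinate points.
\end{proof}

\subsection{The fibration}
Let $G\subset\TT$ be the subgroup that fixes the variables outside $A$. Suppose that some coordinate point of $F$ is stable. Each element of $G\cap H$ fixes a lift of this point up to $a(\C^*)$. Since $H$ acts freely on $\hat X$,
\begin{equation}\label{eq:GH}
G\cap H=a(\C^*),
\end{equation}
and the stable locus of $F$ injects into $X$.

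\begin{lemma}\label{lem:stable}
In case (c) all points of $F$ are stable.
\end{lemma}

\begin{proof}
Suppose not. If $F=Q^3$, let $\Pi\cong\PP^1\times\PP^1$ be the surface $x_0=0$ in $F$, and let $Y\subset X$ be the corresponding toric variety of Lemma \ref{lem:toric}. If $F=Q^4$, we may assume that an unstable point lies on the plane $\Pi=\{x_0'=x_1'=x_2'=0\}$. In this case let $Y\subset X$ be the locus where $x_0',x_1',x_2'$ and all the $t_i$ vanish. The relations hold identically there, so $Y$ is smooth and toric. In both cases $\Pi$ contains $\nu\ge1$ unstable points.

The map $\Pi\dashrightarrow Y$ does not extend over an unstable point, because an extension would have the same Cox coordinates. Let $\beta:S\to\Pi$ and $g:S\to Y$ resolve it, and let $E_\gamma$ be the total exceptional classes of the successive blow-ups. For a boundary divisor $B$ of $Y$, write
$$g^*B=\beta^*B'-\sum_\gamma m_{\gamma B}E_\gamma .$$
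The non-zero divisors $B'$ are the toric boundary curves of $\Pi$. For each $\gamma$, the integers $m_{\gamma B}=B\cdot g_*E_\gamma$ form a linear relation among the rays of $Y$. This relation is non-zero for the first blow-up at each unstable point, and then it has at least two non-zero terms. Since $\ch_2(Y)=\frac12\sum B^2$, we get
$$\ch_2(g^*T_Y)\le\ch_2(\Pi)-\nu .$$

Let $N$ be the normal bundle of $Y$ in $X$. Away from the unstable points, it pulls back to the normal bundle of $\Pi$ in $F$. For $Q^3$ this is $\cO(1,1)$, so $\ch_2(g^*N)\le1$, while $\ch_2(\Pi)=0$. For $Q^4$ it is $\Omega_\Pi(2)$, which is an extension of $\mathcal I_p(1)$ by $\cO$ for a stable point $p$. Saturating this extension on $S$ changes the two first Chern classes by exceptional divisors. Hence $\ch_2(g^*N)\le\frac12-1$, while $\ch_2(\Pi)=\frac32$.

In both cases $\ch_2(g^*T_X)\le1-\nu$. This forces $\nu=1$, and it forces $g(S)$ to have dimension less than two. But then $\Pi$ has a stable coordinate point, so $g$ is generically injective by \eqref{eq:GH}. This is a contradiction.
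\end{proof}

\begin{corollary}\label{cor:fib}
Either $X\cong F$, or $X$ has a $G$-invariant fibration with fiber $F$. In the latter situation, in cases (b) and (c), we may take $C=\PP^1$, $C_0=\C^*$ and the map $(t,p)\mapsto\lambda(t)p$, for a cocharacter $\lambda$ of $\TT$.
\end{corollary}

\begin{proof}
Let $X_0$ be the locus where no variable outside $A$ vanishes. Map it to the space $Z_0$ of values of these variables modulo $H$. By \eqref{eq:GH}, the group $H/a(\C^*)$ acts freely on the set of such values. In case (a) the map is a $\PP^m$-bundle, since stability depends only on which coordinates vanish. In cases (b) and (c) every block meets $A$, so $Z_0$ is a torus on which $\TT$ acts transitively, and the map is a homogeneous bundle with fiber $F$.

If $Z_0$ is a point, then $X_0=F$ is complete and equals $X$. Otherwise, in cases (b) and (c), take any $\lambda$ that acts non-trivially on $Z_0$.
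\end{proof}

\section{Resonant fibers and the classification}\label{sec:proof}

In Sections \ref{ss:res} and \ref{ss:conic} we keep the hypotheses of Section \ref{sec:cox}. We assume that case (b) holds and that $X\not\cong F$, and we derive a contradiction.

\subsection{Resonances}\label{ss:res}
The character group of $G$ is generated by the weights $w_\rho$, $\rho\in A'$, with the single relation
\begin{equation}\label{eq:wrel}
\sum_{A'\cap R_0}l_\rho w_\rho=\sum_{A'\cap R_1}l_\rho w_\rho .
\end{equation}
If this relation involves only two variables, then the other $m-1$ coordinates of $F$ are free variables. The torus that scales them contradicts Proposition \ref{prop:line}.

So \eqref{eq:wrel} involves at least three variables. The weights $w_\rho-w_q$ at the coordinate point $q$ are then distinct and of infinite order. An equality $w_\rho-w_q=k(w_\sigma-w_q)$ with $k\ge2$ holds only if the two monomials on $\hat F$ are $x_\sigma^k$ and $x_\rho x_q^{k-1}$. Hence at most one coordinate point has a resonant weight, unless these monomials are $x_0^2$ and $x_1x_2$.

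Suppose that there is at most one such point, and let $q$ be the lowest of the other coordinate points. By \eqref{eq:conc}, at most one weight bundle at $q$ has positive degree. This contradicts Proposition \ref{prop:crit}.

\subsection{A pencil of conics}\label{ss:conic}
It remains to exclude the case
$$P_0=x_0^2M_0,\qquad P_1=x_1x_2M_1,\qquad P_i=t_iM_i\quad(2\le i\le r),$$
where the $M_i$ are monomials in the variables outside $A$. The coordinates of $F$ are $x_0,x_1,x_2$ and free variables $s_1,\dots,s_h$, with $h\ge0$. We denote the coordinate points of $x_0,s_1,\dots,s_h$ by $q_0,q_1,\dots,q_h$. Their weights are non-resonant. Since $a_{t_i}=2$ and $a(-1)$ fixes no stable point,
\begin{equation}\label{eq:nozero}
x_0,x_1,x_2,s_1,\dots,s_h\ \text{ have no common zero on }X .
\end{equation}

We use rational cocharacters of $\TT$, viewed as vectors $o\in\Q^R$, and extend degrees to them by homogeneity. We write $o(M)$ for the weight of $o$ on a monomial $M$. Given such a cocharacter $w$ and a point $p\in\hat F$, there is a unique $o(w,p)\in w+N_1(X)_\Q$ that moves $p$ to a stable limit as $t\to0$. For a variable that does not vanish at $p$, the corresponding entry is its order of vanishing along the arc. The curve $t\mapsto w(t)p$ has class $o(w,p)+o(-w,p)$.

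We also use the following bound. Suppose that $o^+$ and $o^-$ are non-negative on the non-zero coordinates of $p$, and that $b=o^++o^-$ lies in $N_1(X)_\Q$. Then
\begin{equation}\label{eq:quasi}
\deg\bigl(t\mapsto o^+(t)p\bigr)\le L\cdot b .
\end{equation}
Indeed, after clearing denominators, the sections of $L$ pull back to polynomials in $t$ of degree at most $L\cdot b$.

Let $q$ be the lowest of $q_0,\dots,q_h$. Let $p$ be a general point of the line $\Lambda=\{x_0=s_1=\dots=s_h=0\}$ in $F$. We show that $\Lambda$ sweeps out a surface on which $\ch_2(X)$ is not positive.

\medskip
{\bf Step 1: we may assume that $\hgt(p)\le\hgt(q)$.}
Put $o^\pm=o(\pm\lambda,q)$ and $b=o^++o^-$. By \eqref{eq:nozero}, the non-zero coordinate of $q\in\PP^m$ vanishes nowhere on $\Gamma_q$. Comparing weights in $\widetilde T$ shows that the weight bundle in the direction of another coordinate $x_\rho$ is $\Gamma_q^*\cO(D_\rho)$, of degree $b_\rho$. By \eqref{eq:conc}, these degrees are non-positive for $x_\rho\neq x_1,x_2$. By Proposition \ref{prop:crit}, $n_1=b_{x_1}$ and $n_2=b_{x_2}$ are therefore both positive, say $n_1\ge n_2$. Put
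$$\kappa^\pm=\max_{i\ge2}\ \max\bigl(0,\,o^\pm(M_i)-o^\pm(M_1)\bigr).$$
We claim that $\kappa^++\kappa^-\le n_1+n_2$.

If $q\ne q_0$, then $R_0$ and $R_1$ are singular along $\Gamma_q$, and $t_i=0$ there. By \eqref{eq:jac}, no $M_i$ with $i\geq2$ vanishes on $\Gamma_q$, so $\kappa^\pm=0$.

Let $q=q_0$. Along $\Gamma_q$, the function $M_i$ divides $M_0$. On the $\PP^1$-bundle that compactifies $\cO(n_1)$, take $x_0,x_1$ as fiber coordinates. Keep the variables outside $A$ as on $\Gamma_q$, and set $x_2=s_l=0$ and $t_i=\alpha_ix_0^2M_0/M_i$. This defines a rational map to $X$ that is regular near the section $\Gamma=\{x_1=0\}$. Resolve it away from $\Gamma$ to obtain $g:S\to X$, with $\Gamma^2=n_1$.

The bundle $E=g^*\widetilde T$ has type $(1,\dots,1,0,\dots,0)$. Its subsheaf $E^1$ consists of the solutions $(\dot x_\rho)$ of the linearized relations that vanish outside $A$. The projection $E^1\to\bigoplus_{A'}g^*\cO(D_\rho)$ is an isomorphism on the general fiber. On $S$ the linearized relations read
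$$M_i\dot t_i=2\alpha_ix_0M_0\dot x_0+\beta_ix_1M_1\dot x_2 .$$
Hence $\dot x_2$, and so also the determinant of the projection, vanishes to order at least $\kappa^\pm$ on the components that meet $\Gamma$ over $t=0$ and $t=\infty$. Lemma \ref{lem:ruled}(2) gives
$$0<\ch_2(E)\le\sum_{A'}D_\rho\cdot\xi_\Gamma-\kappa^+-\kappa^-\le n_2-\frac{n_1}{2}-\kappa^+-\kappa^- .$$
This proves the claim.

Now add a rational cocharacter of $G$ to $o^+$ and subtract it from $o^-$. Its $x_1$- and $x_2$-entries are arbitrary. By the claim, we can arrange that
$$o^\pm(x_1)\ge0,\qquad o^\pm(x_2)\ge0,\qquad o^\pm(x_1x_2)\ge\kappa^\pm .$$
Then $o^\pm(t_i)\ge0$ as well. Replace $\lambda$ by a positive multiple of the new $o^+$. This multiplies the heights of all fixed points by the same factor, and \eqref{eq:quasi} gives $\hgt(p)\le\hgt(q)$.

\medskip
{\bf Step 2: comparison with the points $q_l$.}
From now on, put $o^\pm=o(\pm\lambda,p)$ and $b=o^++o^-$. Then $L\cdot b\le\hgt(q_l)$ for all $l$. Set
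$$\gamma^\pm=o^\pm(P_1)-\max\bigl(o^\pm(M_0),o^\pm(M_2),\dots,o^\pm(M_r)\bigr).$$
The vectors $o^\pm-o^\pm(s_l)a$ are non-negative on the non-zero coordinates of $q_l$. The vectors $o^\pm-\frac12\gamma^\pm a$ are non-negative on those of $q_0$. Since $L\cdot a>0$, the bound \eqref{eq:quasi} yields
\begin{equation}\label{eq:signs}
b_{s_l}\le0\quad(1\le l\le h),\qquad\gamma^++\gamma^-\le0 .
\end{equation}

\medskip
{\bf Step 3: the surface swept out by $\Lambda$.}
Let $Y$ be the toric variety of Lemma \ref{lem:toric} that is cut out by $x_0,s_1,\dots,s_h$ and contains $\Lambda$. Exactly two of its boundary divisors, $B_1$ and $B_2$, meet $X_0$. They are given there by $x_1=0$ and $x_2=0$, and they are disjoint by \eqref{eq:nozero}. We call the other boundary divisors {\bf vertical}. Let $\mu$ be the one-parameter group that scales $x_1$ and the $t_i$ on $Y$. Then $\mu$ and $-\mu$ generate the rays of $B_1$ and $B_2$.

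For a boundary divisor or a monomial $B$, let $\varphi^\pm_B(\tau)$ be its order of vanishing along the arc through $p$ with cocharacter $\pm\lambda+\tau\mu$. These functions are non-negative and piecewise linear, with integer slopes. After replacing $\lambda$ by a multiple, their breakpoints are integers. Let $V^\pm$ be the sum of the total variations of the $\varphi_B^\pm$ over all vertical $B$.

Let $S$ be the toric surface with rays $(0,\pm1)$ and $(\pm1,k)$, where $|k|\le K$. For large $K$, the orbit of $p$ under $(\lambda,\mu)$ gives a morphism $g:S\to Y$ whose image is a surface. The two special fibers of $S$ are reduced chains. So a vertical $B$ satisfies
$$(g^*B)^2=-\sum_\pm\sum_k\bigl(\varphi^\pm_B(k+1)-\varphi^\pm_B(k)\bigr)^2 .$$
Moreover, $(g^*B_1)^2+(g^*B_2)^2=(g^*B_1-g^*B_2)^2\le0$. Since the slopes are integers,
$$\ch_2(g^*T_Y)\le-\tfrac12(V^++V^-).$$

The normal bundle of $Y$ is the sum of the line bundles of $D_{x_0}$ and the $D_{s_l}$, each of degree one on the fibers of $S$. The section $\Gamma_p$ has self-intersection zero. So $(g^*D_{s_l})^2\le2b_{s_l}\le0$, by Lemma \ref{lem:ruled}(1) and \eqref{eq:signs}.

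To bound $(g^*D_{x_0})^2$, choose integers $\tau^\pm$ in $[-K,K]$. Contract all components of the special fibers except those with rays $(\pm1,\tau^\pm)$. Half the sum of the two invariant sections of the resulting $\PP^1$-bundle pulls back to an axis $\xi$. Since $2D_{x_0}$ is the class of $P_1/M_0$, we have
$$2\,g^*D_{x_0}\cdot\xi=\sum_\pm\bigl(\varphi^\pm_{P_1}-\varphi^\pm_{M_0}\bigr)(\tau^\pm).$$
By Lemma \ref{lem:ruled}(1), these estimates give
\begin{equation}\label{eq:final}
2\ch_2(g^*T_X)\le\sum_\pm\Bigl(\varphi^\pm_{P_1}(\tau^\pm)-\varphi^\pm_{M_0}(\tau^\pm)-V^\pm\Bigr).
\end{equation}

\medskip
{\bf Step 4: a local inequality.}
Fix a sign and drop it from the notation. We claim that, for every $i\ge2$,
\begin{equation}\label{eq:local}
\min_\tau\varphi_{P_1}(\tau)\le\varphi_{t_i}(0)+V .
\end{equation}
A variable vanishes at the limit point of the arc with parameter $\tau$ exactly when its function is positive at $\tau$. By Lemma \ref{lem:toric}, at most one of $R_1,\dots,R_r$ is singular at this point. On an interval where a block is singular and one of its variables $x$ vanishes, $\varphi_x$ equals $\varphi_B$ for a boundary divisor $B$. Finally, $\varphi_{B_1}$ is non-decreasing, and once it is positive all vertical $\varphi_B$ stay constant as $\tau\to+\infty$. The symmetric statement holds for $B_2$.

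Suppose first that $\varphi_{M_i}$ has a zero, and let $\tau'$ be one nearest to $0$. By symmetry, assume that $\tau'\ge0$. On $(0,\tau')$ we have $\varphi_{B_1}=0$, since otherwise $\varphi_{M_i}$ would stay constant and positive. Wherever $\varphi_{t_i}>0$ on this interval, $R_i$ is singular. There $\varphi_{t_i}$ agrees with a vertical $\varphi_B$ or with the non-increasing function $\varphi_{B_2}$. Hence $\varphi_{P_1}(\tau')=\varphi_{t_i}(\tau')\le\varphi_{t_i}(0)+V$.

Suppose now that $\varphi_{M_i}>0$ everywhere. For $\tau\gg0$, both $x_1$ and $t_i$ vanish. Then $R_i$ is singular, so $R_1$ is not, and $\varphi_{M_1}=0$. By \eqref{eq:nozero}, $\varphi_{x_1}$ has a largest zero $\tau''$, and $\varphi_{x_2}=0$ on $[\tau'',\infty)$. Let $\tau'$ be the first zero of $\varphi_{M_1}$ in $[\tau'',\infty)$. On $(\tau'',\tau')$ the block $R_1$ is singular, so $\varphi_{x_1}=\varphi_B$ there for some $B$. This $B$ is vertical, because $t_i$ vanishes on $B_1$ and $B_2$, and $R_i$ cannot be singular too. Hence $\varphi_{P_1}(\tau')=\varphi_{x_1}(\tau')\le V$. This proves \eqref{eq:local}.

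\medskip
We now choose $\tau^\pm$ in \eqref{eq:final}. If the maximum that defines $\gamma^\pm$ is attained by $M_0$, take $\tau^\pm=0$. Otherwise $\gamma^\pm=\varphi^\pm_{t_i}(0)$ for some $i$, and we take an integer $\tau^\pm$ that minimizes $\varphi^\pm_{P_1}$. By \eqref{eq:local}, in either case the corresponding term of \eqref{eq:final} is at most $\gamma^\pm$. By \eqref{eq:signs}, $\ch_2(g^*T_X)\le0$. This is the desired contradiction.

\subsection{The classification}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\eta$ be the hyperplane class. We have $\ch_2(\PP^n)=\frac{n+1}2\eta^2$ and $\ch_2(Q^n)=\frac{n-2}2\eta^2$. So the three manifolds in the statement have positive $\ch_2$.

Conversely, suppose that $\ch_2(X)$ is positive. Assume first that $X$ is not rational. The rational quotient of $X$ is then a curve of positive genus, so the quotient map is a morphism. Over an open subset of this curve, $X$ is equivariantly a product with a projective toric manifold. By \cite[Proposition 3.2]{Bat} and \cite[Corollary 2.6]{CFH}, every projective toric manifold of positive dimension contains an invariant open subset $\PP^m\times(\C^*)^k$ with $m\ge1$. The subtorus that acts only on $\PP^m$ contradicts Theorem \ref{thm:fib}.

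So $X$ is rational, and Section \ref{sec:cox} applies. Suppose that $X\not\cong F$. By Corollary \ref{cor:fib}, $X$ has an invariant fibration with fiber $F$. In cases (a) and (c) of Proposition \ref{prop:types}, the identity component of $G$ acts on $F$ as a maximal torus of its automorphism group. The invariant curves are lines and, on $Q^3$, conics of type $(2,2,2)$. This contradicts Theorem \ref{thm:fib}. Case (b) is excluded by Sections \ref{ss:res} and \ref{ss:conic}. Hence $X\cong F$, which is $\PP^n$, $Q^3$ or $Q^4$.
\end{proof}

\end{document}
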